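\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\OO}{{\mathcal O}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Set-theoretic complete intersections in the stable range}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a local complete intersection of dimension $d$ in affine $n$-space over an infinite field is a set-theoretic complete intersection whenever $n\geq 2d+2$. This answers a question of Murthy in that range. We deduce it from an extension of the Ferrand--Szpiro construction to all dimensions, valid over any Noetherian ring.
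\end{abstract}

\begin{footnotesize}
\setcounter{tocdepth}{1}
\tableofcontents
\end{footnotesize}

\section{Introduction}

This article concerns a question raised by Murthy in \cite{Mur75}: is every local complete intersection $X\subset\A^n_k$ of dimension $d$ the zero set of $n-d$ polynomials? For curves the answer is positive, by work of Ferrand and Szpiro when $n=3$ \cite{Fer75,Szp79} and of Mohan Kumar in general \cite{MK78}. Their argument has two steps. One first thickens $X$ to a local complete intersection with free conormal module, and one then passes from generators of the conormal module to global equations.

The second step is available in every dimension. Mohan Kumar proved that a local complete intersection with free conormal module is a complete intersection when $n\geq 2d+2$ \cite{MK78}, and Boraty\'nski proved that it is a set-theoretic complete intersection for any $n$ \cite{Bor78}. The difficulty lies in the first step. Ferrand's construction changes the conormal module by line bundles. This suffices on a curve, but in higher dimension $K_0(X)$ is usually far from being generated by line bundles. There are results for surfaces, in positive characteristic or under hypotheses on zero-cycles \cite{BMS89,Lyu88,Das17}, and for curves in more general rings \cite{Zen05,MZ25}. We know of no published result covering all local complete intersections of a given dimension $d\geq 3$, even for large $n$. We answer the question throughout Mohan Kumar's range.

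\begin{thmintro}\label{thm:affine}
Let $k$ be a field and let $X\subset\A^n_k$ be a local complete intersection of pure dimension $d$. Suppose that $n\geq 2d+2$ if $k$ is infinite, and that $n\geq 2d+3$ if $k$ is finite. Then $X$ is a set-theoretic complete intersection.
\end{thmintro}

No assumption is made on the characteristic or on the Chern classes of $X$, and $X$ may be singular or nonreduced. The theorem follows from a solution of the first step which needs neither a base field nor a regular ambient ring.

\begin{thmintro}\label{thm:conormal}
Let $A$ be a Noetherian ring, let $I\subset A$ be a local complete intersection ideal of height $c$, and let $d=\dim A/I$. Suppose that $c\geq d+3$, or that $c\geq d+2$ and all residue fields of $A/I$ are infinite. Then there is a local complete intersection ideal $J\subset I$ such that $\sqrt J=\sqrt I$ and $J/J^2$ is a free $A/J$-module of rank $c$.
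\end{thmintro}

In a general smooth affine variety, the cycle class of a set-theoretic complete intersection is torsion. The converse was studied for curves by Zeng \cite{Zen05}. Combining Theorem \ref{thm:conormal} with known results on motivic cohomotopy, we obtain it in all dimensions.

\begin{thmintro}\label{thm:torsion}
Let $k$ be an infinite perfect field of characteristic $\neq 2$ in which $-1$ is a sum of squares. Let $V$ be a smooth connected affine $k$-variety of dimension $n$, and let $X\subset V$ be an irreducible local complete intersection of dimension $d$, with $n\geq 2d+3$. Then $X$ is a set-theoretic complete intersection in $V$ if and only if its class in $\CH^{n-d}(V)$ is torsion.
\end{thmintro}

We do not settle Murthy's question for $n\leq 2d+1$. Remark \ref{rem:limit} explains why our construction stops there.

As in \cite{Bor86}, the problem reduces to finding equations for the zero section of a vector bundle. We split off a coordinate $y$ and, in the affine chart $y\neq 0$ of the associated projective bundle, construct a subscheme $P$ which is finite over the base and has trivial normal bundle (Section \ref{sec:finite}). This is easier than thickening a section, because $P$ can be supported on a cover over which the bundle splits. Next, we find a family $\Gamma$ of complete intersection curves on which $P$ is the support of an ample divisor (Section \ref{sec:zero}). It remains to cut out the vertex of the cone over $\Gamma$ by two equations. The tool for this is an algebraic statement, which we prove first (Section \ref{sec:two}). The three theorems are deduced in Section \ref{sec:applications}.

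\subsection*{Conventions}
Rings are commutative and Noetherian, and projective modules are finitely generated of constant rank. An ideal is a \emph{local complete intersection of height $c$} if it is generated by a regular sequence of length $c$ at each prime containing it. For a projective module $E$ we set $\VV(E):=\Spec\Sym(E)$.

For a ring $R$, we write $\bar R$ for its quotient by the Jacobson radical. We set $\varepsilon(R)=0$ if all residue fields of $R$ are infinite, and $\varepsilon(R)=1$ otherwise. If $\dim\bar R\leq d$, then the same bound holds for every finite $R$-algebra. In this case a projective module of rank $>d$ has a free summand of rank one (Serre), and is free if it is stably free (Bass); see \cite[Chapter IV]{Bas68}. A \emph{monogenic cover} of $R$ is an algebra $R[t]/(p)$ with $p$ monic of positive degree.

\section{Two equations}\label{sec:two}

\subsection{Closed sets with affine complement}

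The following criterion defines a closed set by two equations once it is contained in a suitable divisor.

\begin{prop}\label{prop:two}
Let $A$ be a ring, $J\subset A$ an ideal and $y\in A$. Suppose that
\begin{enumerate}[label=(\roman*),noitemsep]
\item the scheme $U:=\Spec A\smallsetminus V(J)$ is affine;
\item there is $z\in J$ such that $V(J)\cap D(y)$ is an open subset of $V(z)\cap D(y)$.
\end{enumerate}
Then there are $a,b\in J+(y)$ with $\sqrt{(a,b)}=\sqrt{J+(y)}$.
\end{prop}

We begin with some notation. By (ii), a sufficiently high power $J^m$ generates the same ideal of $A_y/(z)$ as an idempotent. Replacing $J$ by $(z)+J^m$ and clearing denominators, we may assume that there is $e\in A$, congruent to a power of $y$ modulo $J$, such that $eJ\subset(z)$. Let $O$ be the localization of $A_y$ at $1+JA_y$. Then $e$ is a unit of $O$, and $JO=zO$ lies in the Jacobson radical of $O$.

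Let $B:=\Gamma(U,\OO_U)$, so that $JB=B$ by (i). We also write $J$ for the image of $J$ in $B$. This image is an $A$-submodule of $B$, and in general not an ideal. Since $B_g=A_g$ for all $g\in J$, we have
\begin{equation}\label{eq:poles}
\text{for every } f\in B,\qquad J^nf\subset J\quad\text{for all } n\gg0.
\end{equation}

The map $\Spec O_z\to\Spec A$ factors through $U$, which gives a homomorphism $B\to O_z$. We say that $f\in B$ is \emph{pure of order $n\in\Z$} if its image is $z^n$ times the image of a unit of $O$. Products of pure elements are pure. If $f$ is pure of order $n$ and $g$ maps into $z^{n+1}O$, then $f+g$ is pure of order $n$.

We need two examples. As $e\in eJB\subset zB$, we can write $e=z\tau$, and $\tau\in B$ is pure of order $-1$. The element $z$ and the elements $z+g^2$, for $g$ in a finite generating set of $J$, are pure of order $1$. We list them as $u_1,\ldots,u_l\in J$. They generate the unit ideal of $B$.

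\subsection{Removing the poles}

\begin{lem}\label{lem:pair}
For every $j$ with $0\leq j\leq l$, there are a pure element $\alpha\in J$ and an element $\beta\in J+(u_1,\ldots,u_j)B$ such that $\alpha B+\beta B=B$.
\end{lem}

\begin{proof}
We use descending induction on $j$, starting with $(\alpha,\beta)=(z,1)$ for $j=l$. Suppose that $(\alpha,\beta)$ is given for some $j\geq1$, and set $u:=u_j$. Replacing $\beta$ by $\beta+u\alpha\tau^M$ with $M\gg0$, we may assume that $\beta$ is pure. Write
\[
\beta\equiv\beta_0+ur\pmod{(u_1,\ldots,u_{j-1})B},\qquad \beta_0\in J,\ r\in B.
\]
By \eqref{eq:poles}, there are $K\geq 1$ and $w\in J$ such that $u^K\beta=w$ in $B$. The element $w$ is pure. Having fixed $K$, we choose $N$ so large that $\alpha^Nr^K\in J$ and that
\[
a:=\alpha^N+w\in J
\]
is pure. This is possible by \eqref{eq:poles} and because $\alpha\in zO$. As $a\equiv\alpha^N$ modulo $\beta B$, we have $aB+\beta B=B$.

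In the ring $B':=B/(a,u_1,\ldots,u_{j-1})$ we find
\[
\beta(\beta-\beta_0)^K=\beta u^Kr^K=-\alpha^Nr^K\in J.
\]
Expanding the left-hand side gives $\beta^{K+1}\in J\Lambda$, where $\Lambda:=\sum_{i=0}^KA\beta^i\subset B'$. In particular $\Lambda$ is a subring, and $\beta^{(K+1)s}\in J^s\Lambda$ for all $s\geq 1$. By \eqref{eq:poles}, $J^s\Lambda$ lies in the image of $J$ when $s$ is large. Hence there is $q\in B$ with
\[
\beta':=\beta^{(K+1)s}-qa\in J+(u_1,\ldots,u_{j-1})B.
\]
The pair $(a,\beta')$ has the required properties for $j-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
For $j=0$, the lemma gives $a,b_0\in J$ with no common zero on $U$ and with $a$ pure. Let $W$ be the closure of $V(a)\cap U$ in $\Spec A$. We claim that $W\cap V(J)\subset V(y)$.

Otherwise, some point of $V(J)\cap D(y)$ has a generization $\mathfrak p\in V(a)\cap U$. Then $\mathfrak p$ belongs to $\Spec O$. It does not contain $J$, so it belongs to $\Spec O_z$. But $a$ is a unit in $O_z$, a contradiction.

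We can therefore write $y^n=f+g$ with $n\geq1$, $f\in J$ and $g$ vanishing on $W$. Set $b:=b_0+g\in J+(y)$. On $V(a)\cap U$ the function $b$ has the same values as $b_0$, so it has no zero there. On $V(J)$ it equals $y^n$. Thus $V(a,b)=V(J)\cap V(y)$.
\end{proof}

\section{Finite subschemes with trivial normal bundle}\label{sec:finite}

\subsection{General position}

The next lemma replaces generic choices over a field. It is close to the avoidance theorem of Gabber, Liu and Lorenzini \cite[\S2]{GLL15}.

\begin{lem}\label{lem:avoid}
Let $R$ be a ring of dimension $\leq d$, and let $\Sigma\subset\A^M_R$ be a constructible set whose fibers over $\Spec R$ all have codimension $>d$. Then there are a monogenic cover $R'$ of $R$ and an $R$-morphism $\Spec R'\to\A^M_R$ whose image misses $\Sigma$. If $\varepsilon(R)=0$, one can take $R'=R$.
\end{lem}

\begin{proof}
Suppose first that $\varepsilon(R)=0$. For $x\in\A^M_R$ lying over $\mathfrak p$, set
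\[
\delta(x):=\dim R/\mathfrak p+\operatorname{trdeg}_{\kappa(\mathfrak p)}\kappa(x).
\]
By the dimension inequality \cite[Theorem 15.5]{Mat86}, $\delta$ drops strictly under proper specialization. We have $\delta<M$ on $\Sigma$, hence on its closure. It is therefore enough to show that a closed set $\Sigma$ on which $\delta<M$ is missed by a section.

If $M=0$, such a set is empty. If $M>0$, choose $a_1\in R$ such that $t_1-a_1$ vanishes at no generic point of $\Sigma$. This is possible because each generic point excludes at most one coset of a prime ideal, and a group is not a finite union of cosets of subgroups of infinite index (B.~H.~Neumann). On $\Sigma\cap V(t_1-a_1)\subset\A^{M-1}_R$ we have $\delta<M-1$, and we conclude by induction.

In general, let $R\langle t\rangle$ be the localization of $R[t]$ at the monic polynomials. It has the same dimension as $R$ \cite[Chapter IV, \S1]{Lam06}. Its residue fields are infinite, since $t^q-t$ is a unit for all $q\geq2$. We thus obtain a morphism $\Spec R\langle t\rangle\to\A^M_R$ missing $\Sigma$. As $\Sigma$ is constructible, this extends to a morphism $\Spec R[t]_f\to\A^M_R$ missing $\Sigma$, for some monic $f$. We take $R':=R[t]/(tf-1)$.
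\end{proof}

We will apply the lemma to $\bar R$, and then lift the monic polynomial and the coordinates of the point to $R$. The codimension estimates come from two facts. Let $Y\subset\PP^N$ be an integral closed subvariety over an algebraically closed field, and let $m\geq2$.
\begin{enumerate}[label=(B\arabic*),noitemsep]
\item If $\dim Y\geq1$, the forms of degree $m$ vanishing on $Y$ have codimension at least $m+1$.
\item If $\dim Y\geq2$, the forms $h$ of degree $m$ for which $Y\cap V(h)$ is not irreducible of dimension $\dim Y-1$ lie in a closed set of codimension at least $m-1$.
\end{enumerate}
The first is elementary. The second is due to Benoist \cite[Th\'eor\`eme 0.4 of the arXiv version]{Ben11}.

\subsection{Thickening along a line bundle}

We recall a variant of Ferrand's construction \cite{Fer75}.

\begin{lem}\label{lem:ferrand}
Let $J\subset S$ be a local complete intersection ideal of height $r$ with $J/J^2=Q\oplus L$, where $L$ is invertible. For every $m\geq1$, there is a local complete intersection ideal $J'$ with $J^m\subset J'\subset J$ and $J'/JJ'\simeq Q\oplus L^{\otimes m}$.
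\end{lem}

\begin{proof}
Lift $Q$ to a projective $S/J^m$-module $\tilde Q$, and lift the inclusion of $Q$ to a map $\tilde Q\to J/J^{m+1}$. Let $J'$ be the ideal generated by $J^m$ and by lifts of the image. Locally, $J$ is generated by a regular sequence $f_1,\ldots,f_r$ whose first $r-1$ terms lift a basis of $\tilde Q$. Then $J'=(f_1,\ldots,f_{r-1},f_r^m)$, which is a complete intersection. The induced map $Q\to J'/JJ'$ is thus injective, with invertible cokernel locally generated by $f_r^m$. The natural map from $\Sym^m(J/J^2)$ onto this cokernel factors through $L^{\otimes m}$, and so identifies the cokernel with $L^{\otimes m}$.
\end{proof}

\subsection{The construction}

The subschemes produced below are framed correspondences in the sense of Voevodsky. The use of power maps on line bundles follows the pattern of Adams' work on the groups $J(X)$ \cite{Ada63}.

\begin{prop}\label{prop:framed}
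Let $R$ be a ring with $\dim\bar R\leq d$, and let $E$ be a projective $R$-module of rank $r\geq d+1+\varepsilon(R)$. There is a closed subscheme $P\subset\VV(E)$, finite and surjective over $\Spec R$, whose ideal $I_P$ is such that $I_P/I_P^2$ is generated by $r$ elements.
\end{prop}

\begin{proof}
We will show that, for $r\geq d+1$, the conclusion holds after base change to a monogenic cover $R'=R[t]/(p)$, with $R'=R$ if $\varepsilon(R)=0$. This suffices. Indeed, if $\varepsilon(R)=1$ we write $E=E_0\oplus R$ and apply this statement to $E_0$. The scheme $\VV(E_0)_{R'}$ is the hypersurface $p(t)=0$ in $\VV(E)=\VV(E_0)\times\A^1$, so one more generator is enough.

\smallskip
\emph{Step 1: a splitting cover inside $\VV(E)$.} Choose $F$ such that $E\oplus F$ is free, and let $Y$ be the product over $R$ of the complete flag bundles of $E$ and $F$. It is smooth and projective, of relative dimension $e$ say. Let $G\subset\operatorname{Pic}(Y)$ be the subgroup generated by the tautological line bundles. The classes of $E$ and $\Omega_{Y/R}$ in $K_0(Y)$ are sums of classes of elements of $G$, and there is an embedding $Y\subset\PP^N_R$ with $\OO(1)\in G$.

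Fix $m\geq d+2$, and let $H$ be the affine space over $R$ of $e$-tuples $g=(g_1,\ldots,g_e)$ of forms of degree $m$. Let $H_0\subset H$ be the open set over which $Z_g:=Y\cap V(g)$ is finite. Applying (B1) to one form at a time, we see that $H\smallsetminus H_0$ has codimension $>d$ in each fiber. Over $H_0$ the schemes $Z_g$ form a finite, flat and surjective family of complete intersections in $Y$. Let $\mathcal A$ be the corresponding locally free sheaf of algebras.

Since $H_0$ is quasi-affine, the sheaf $\mathcal Hom(E,\mathcal A)$ is generated by finitely many global sections, say $M$ of them. A point of $H_0\times\A^M$ then determines a scheme $Z_g$ and a morphism $Z_g\to\VV(E)$. The points for which this morphism is a closed immersion form an open set. Let $\Sigma$ be its complement in $H\times\A^M$.

We claim that $\Sigma$ has codimension $>d$ in each geometric fiber. A morphism from a finite scheme over an algebraically closed field fails to be a closed immersion only if it contracts a subscheme $\zeta$ of length two to a reduced point. The subschemes $\zeta\subset Y$ of length two form a family of dimension $2e$. The inclusion $\zeta\subset Z_g$ imposes $2e$ independent linear conditions on $g$. For fixed $\zeta$ and $g\in H_0$, the contraction of $\zeta$ imposes $r$ independent linear conditions on $\A^M$. The bad locus over $H_0$ thus has codimension at least $r>d$, which proves the claim.

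We apply Lemma \ref{lem:avoid} to $\bar R$ and lift. This gives an $R'$-point of $H\times\A^M$ which misses $\Sigma$ at all closed points, hence everywhere. We obtain a complete intersection $Z\subset Y_{R'}$, finite, flat and surjective over $R'$, with a closed immersion $Z\subset\VV(E)_{R'}$. As $Z\to\Spec R'$ is a local complete intersection morphism, this immersion is regular, and the virtual cotangent bundle can be computed from either embedding \cite[Appendix B.7]{Ful98}. If $Q$ denotes the conormal module of $Z$ in $\VV(E)_{R'}$, we get
\[
[E]-[Q]=[\Omega_{Y/R}]-e[\OO(-m)]\quad\text{in }K_0(Z).
\]
In particular, $r-[Q]$ lies in the subgroup generated by the classes $[L]-1$ with $L\in G$.

\smallskip
\emph{Step 2: a computation in $K_0(Z)$.} Let $\mathcal M\subset K_0(Z)$ be the additive \emph{monoid} generated by the elements $[L]^j-[L]$, for $L\in G$ and $j\geq1$. We show that $r-[Q]\in\mathcal M$.

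For each $L\in G$ there are $L_1,\ldots,L_s\in G$ with $[L]+\sum_i[L_i]=s+1$. Indeed, this holds for the tautological line bundles because $E\oplus F$ is free, and it is preserved by duals and tensor products. Applying the Adams operation $\psi^j$ and subtracting, we find
\[
-([L]^j-[L])=\sum_i([L_i]^j-[L_i]).
\]
Hence $\mathcal M$ is a group, and it contains $[L]^j([L]-1)$ for all $j\geq1$. Since $1-[L]$ is nilpotent, $1$ is an integral combination of positive powers of $[L]$. It follows that $[L]-1\in\mathcal M$, and so $r-[Q]\in\mathcal M$.

\smallskip
\emph{Step 3: thickening.} Write $r-[Q]=\sum_\nu([L_\nu]^{j_\nu}-[L_\nu])$ with $L_\nu\in G$ and $j_\nu\geq 1$. Isomorphism classes of projective modules are unchanged by nilpotent thickenings. On any thickening of $Z$, a projective module of rank $r>d$ has each line bundle as a direct summand, by Serre's theorem. We may therefore apply Lemma \ref{lem:ferrand} to the pairs $(L_\nu,j_\nu)$ one after the other. The result is a thickening $P\subset\VV(E)_{R'}$ of $Z$ whose conormal module is stably free of rank $r>d$, hence free.
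\end{proof}

\section{The zero section of a vector bundle}\label{sec:zero}

\subsection{A family of curves}

Let $R$, $E$ and $P$ be as in Proposition \ref{prop:framed}, and let $q_1,\ldots,q_r\in I_P$ generate $I_P/I_P^2$. Set $S:=\Sym(E)[y]$, with $E$ and $y$ in degree one, and $\PP:=\operatorname{Proj}S$. We identify $\VV(E)$ with $D_+(y)$. Being finite over $R$, the scheme $P$ is closed in $\PP$.

\begin{lem}\label{lem:curve}
There are homogeneous elements $h_1,\ldots,h_{r-1}\in S$ of positive degree such that $\Gamma:=V_+(h_1,\ldots,h_{r-1})$ contains the set $P$ and
\begin{enumerate}[label=(\roman*),noitemsep]
\item $\Gamma\smallsetminus P$ is affine;
\item $P$ is an open subset of the zero set of $q_r$ on $\Gamma\cap D_+(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Over a geometric point of $\Spec\bar R$, call a closed subset of the fiber of $\PP$ \emph{$i$-good} if each of its irreducible components has dimension $r-i$ and meets $P$. We choose the $h_i$ in turn so that the geometric fibers of $\Gamma_i:=V_+(h_1,\ldots,h_i)$ over $\Spec\bar R$ are $i$-good. This holds for $i=0$, since $P$ is surjective over $\Spec R$.

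Let $1\leq i\leq r-1$. The $R$-module $\Sym(E)/I_P^2$ is generated by finitely many elements, say $\ell$. Choose $m\geq d+\ell+2$ so large that the map
\[
S_m\to\Sym(E)/I_P^2,\qquad h\mapsto h/y^m,
\]
is onto. A preimage of $q_i$ and a finite set of generators of the kernel give an affine space $\A^M_R$ of forms $h$ with $h/y^m\equiv q_i\pmod{I_P^2}$. Over each geometric point, $\A^M$ maps onto an affine subspace of codimension $\leq\ell$ in the space of all forms of degree $m$.

Let $\Sigma\subset\A^M_{\bar R}$ be the set of points at which $\Gamma_{i-1}\cap V_+(h)$ is not $i$-good. It is constructible, as one sees by spreading out the geometric components of a generic fiber and using Noetherian induction \cite[IV, \S9.7]{EGA}. A component $C$ of a geometric fiber of $\Gamma_{i-1}$ has dimension $\geq2$, and $C\cap V_+(h)$ contains the nonempty set $C\cap P$. So $h\notin\Sigma$ as soon as every such $C\cap V_+(h)$ is irreducible of dimension $r-i$. By (B2), the fibers of $\Sigma$ have codimension at least $m-1-\ell>d$.

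Lemma \ref{lem:avoid} now provides a monogenic cover $R_i$ of $R$ and a form $h_i'\in S_m\otimes R_i$ in our family which avoids $\Sigma$. Let $h_i\in S$ be its norm. A geometric fiber of $V_+(h_i)$ is the union of the fibers of $V_+(h_i')$ above it. Hence the fibers of $\Gamma_i$ are $i$-good, and the induction is complete.

We now prove (ii). Let $R''$ be the tensor product of the $R_i$. The elements $h_i'/y^{\deg h_i'}$ and $q_r$ generate $I_P\otimes R''$ modulo its square. By Nakayama's lemma, their zero set in $\VV(E)_{R''}$ is the disjoint union of $P_{R''}$ and a closed set. The finite projection to $\VV(E)$ maps this zero set onto the zero set of $q_r$ on $\Gamma\cap D_+(y)$, and $P_{R''}$ is the full preimage of $P$. This gives (ii).

By (ii), $P$ has an open neighborhood in $\Gamma$ on which it is the zero set of $q_r$. Gluing the trivial line bundles on this neighborhood and on $\Gamma\smallsetminus P$ by means of $q_r$, we obtain a line bundle $\mathcal L$ on $\Gamma$ with a section whose zero set is $P$. On each component of a closed fiber of $\Gamma$, this section has a finite nonempty set of zeros. Thus $\mathcal L$ is ample on the closed fibers, and therefore ample \cite[III, 4.7.1]{EGA}. Assertion (i) follows.
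\end{proof}

\subsection{Equations for the zero section}

\begin{thm}\label{thm:zero}
Let $R$ be a ring with $\dim\bar R\leq d$, and let $N$ be a projective $R$-module of rank $c\geq d+2+\varepsilon(R)$. Then the augmentation ideal $S_+$ of $S=\Sym(N)$ contains $c$ elements generating an ideal with the same radical as $S_+$.
\end{thm}

\begin{proof}
By Serre's theorem we can write $N=E\oplus Ry$, where $E$ has rank $r=c-1$. Choose $P$ as in Proposition \ref{prop:framed} and $h_1,\ldots,h_{c-2}$ as in Lemma \ref{lem:curve}. Let $A:=S/(h_1,\ldots,h_{c-2})$, and let $J\subset A_+$ be the ideal generated by the forms of positive degree vanishing on $P$.

We check the hypotheses of Proposition \ref{prop:two}. The complement of $V(J)$ is the preimage of $\Gamma\smallsetminus P$ under the affine morphism $\Spec A\smallsetminus V(A_+)\to\Gamma$, so it is affine. For $m$ large, $z:=y^mq_r$ is an element of $J$. Since $\Spec A_y=(\Gamma\cap D_+(y))\times\mathbb G_m$, Lemma \ref{lem:curve}(ii) shows that $V(J)\cap D(y)$ is open in $V(z)\cap D(y)$.

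We obtain $a,b\in A_+$ with $V(a,b)=V(J)\cap V(y)$. This set is $V(A_+)$, because $P\subset D_+(y)$. The required elements are $h_1,\ldots,h_{c-2}$ and lifts of $a$ and $b$ to $S_+$.
\end{proof}

\begin{rem}\label{rem:limit}
Suppose that $\Spec R$ is a smooth connected variety. A finite flat local complete intersection $P\subset\VV(E)$ is rationally equivalent in $\PP$ to a multiple of the zero section. If its normal bundle is trivial, its self-intersection vanishes, and so the top Chern class of $E$ is torsion. This can fail when $E$ has rank $d$. The rank hypothesis $r\geq d+1$ in Proposition \ref{prop:framed} is therefore needed, and smaller codimensions require another construction.
\end{rem}

\section{Applications to local complete intersections}\label{sec:applications}

\subsection{Free conormal modules and affine space}

\begin{proof}[Proof of Theorem \ref{thm:conormal}]
Let $R$ be the $I$-adic completion of $A$. Then $IR$ lies in the Jacobson radical, so $\dim\bar R\leq d$ and $\varepsilon(R)=\varepsilon(A/I)$. Lift $I/I^2$ to a projective $R$-module $N$ of rank $c$, and lift $N\to I/I^2$ to a map $N\to IR$. This map is onto by Nakayama's lemma. It extends to an $R$-algebra homomorphism $\Sym(N)\to R$ sending the augmentation ideal onto $IR$.

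By Theorem \ref{thm:zero}, there are $f_1,\ldots,f_c\in IR$ generating an ideal which contains a power of $IR$. Let $J\subset I$ be the preimage of this ideal in $A$. Then $\sqrt J=\sqrt I$, and $J/J^2=JR/J^2R$ is generated by $c$ elements. At a prime containing it, $J$ is thus generated by $c$ elements and has grade $c$, so these elements form a regular sequence. Hence $J$ is a local complete intersection. The module $J/J^2$ is projective of rank $c$ and has $c$ generators, so it is free.
\end{proof}

We now use the following theorem of Mohan Kumar \cite{MK78} and Mandal \cite{Man84}, in which $\mu$ denotes the minimal number of generators. If an ideal $J\subset B[T]$ contains a monic polynomial and $\mu(J/J^2)\geq\dim(B[T]/J)+2$, then $\mu(J)=\mu(J/J^2)$. Applying it to the ideal $J$ of Theorem \ref{thm:conormal} gives the next statement.

\begin{cor}\label{cor:monic}
Let $A=B[T]$, and let $I\subset A$ be a local complete intersection ideal of height $c$ containing a monic polynomial. If $c\geq\dim(A/I)+2+\varepsilon(A/I)$, then $I$ is generated up to radical by $c$ elements.
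\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
After a change of variables, the ideal of $X$ contains a polynomial which is monic in $x_n$. Its height is $n-d$, and Corollary \ref{cor:monic} applies.
\end{proof}

\begin{rem}
An ideal of $\Z[x_1,\ldots,x_n]$ of height at least two also contains a monic polynomial after a change of variables \cite[Chapter III, \S3]{Lam06}. A local complete intersection in $\A^n_\Z$ of dimension $d$ and codimension at least $d+3$ is therefore a set-theoretic complete intersection.
\end{rem}

\subsection{Smooth affine varieties}

Let $k$, $V=\Spec A$ and $X$ be as in Theorem \ref{thm:torsion}, and set $c:=n-d$, so that $n\leq2c-3$. Let $Q_{2c}$ be the quadric $\sum_{i=1}^cx_iy_i=z(1-z)$, and let $Z\subset Q_{2c}$ be defined by $x_1=\dots=x_c=z=0$. The complement of $Z$ is $\A^1$-contractible \cite{ADF17}, and the coordinates $x_i$ give $\A^1$-equivalences
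\begin{equation}\label{eq:sphere}
Q_{2c}\simeq Q_{2c}/(Q_{2c}\smallsetminus Z)\simeq\A^c/(\A^c\smallsetminus\{0\}).
\end{equation}

Suppose that $J\subset A$ has height $c$ and that $f=(f_1,\ldots,f_c)$ generates $J/J^2$. There are $s\in J$ and $g_i\in A$ with $J=(f,s)$ and $s(1-s)=\sum f_ig_i$. They define a morphism $V\to Q_{2c}$, whose class $\sigma(J,f)\in[V,Q_{2c}]_{\A^1}$ is the \emph{Segre class}. We use the following results.
\begin{enumerate}[label=(\alph*)]
\item The set $[V,Q_{2c}]_{\A^1}$ coincides with the group of $S^1$-stable maps, and the Segre class identifies the Euler class group $E^c(A)$ with it \cite[Theorem 1]{AF22}.
\item If the class of $(J,f)$ in $E^c(A)$ is zero, then $J$ is generated by $c$ elements \cite[Theorem 4.2]{BS02}. This requires $2c\geq n+3$.
\item The fundamental class and the squaring map form a rational $\A^1$-fiber sequence $Q_{2c}\to K(\Z(c),2c)\to K(\Z(2c),4c)$ \cite{AFH22}. This requires $-1$ to be a sum of squares.
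\end{enumerate}

\begin{lem}\label{lem:kernel}
The homomorphism $[V,Q_{2c}]_{\A^1}\to\CH^c(V)$ given by $\varphi\mapsto\varphi^*[Z]$ has torsion kernel.
\end{lem}

\begin{proof}
The homotopy sheaves of $K(\Z(2c),4c)$ vanish below degree $2c$. By (c), the map $Q_{2c}\to K(\Z(c),2c)$ is then a rational isomorphism on $\A^1$-homotopy sheaves in degrees $\leq2c-2$. In these degrees the homotopy sheaves of $Q_{2c}$ are $S^1$-stable, by Morel's suspension theorem \cite[Chapter 6]{Mor12}. Let $\mathcal F$ be the fiber of the induced map from the $S^1$-suspension spectrum of $Q_{2c}$ to the Eilenberg--Mac Lane spectrum of $\Z(c)[2c]$. The sheaves $\pi_i\mathcal F$ are torsion for $i\leq2c-3$, hence for $i\leq n$.

The kernel in question is a quotient of $[V_+,\mathcal F]$. This group has a finite filtration whose graded pieces are subquotients of the torsion groups $H^i_{\mathrm{Nis}}(V,\pi_i\mathcal F)$ with $0\leq i\leq n$.
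\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
Suppose that $X$ is the zero set of $c$ functions. The cycle of their zero scheme is a positive multiple of $[X_{\mathrm{red}}]$, and it represents the top Chern class of a trivial bundle. Hence $[X]$ is torsion.

Conversely, suppose that $[X]$ is torsion. Let $J$ be given by Theorem \ref{thm:conormal}, let $f$ lift a basis of $J/J^2$, and let $\varphi\colon V\to Q_{2c}$ be the associated morphism. Then $\varphi^*[Z]$ is the cycle of $A/J$, a multiple of $[X_{\mathrm{red}}]$. By Lemma \ref{lem:kernel}, we have $m[\varphi]=0$ for some $m\geq1$. Set
\[
f':=(f_1^{2m},f_2,\ldots,f_c),\qquad J':=(f')+J^{2m+1}.
\]
Then $\sqrt{J'}=\sqrt J$, and $f'$ generates $J'$ near $X$.

The same construction applied to the ideal of $Z$ gives a morphism $\rho\colon Q_{2c}\to Q_{2c}$ with $\sigma(J',f')=[\rho\circ\varphi]$. Under \eqref{eq:sphere}, the map $\rho$ corresponds to $(x_1^{2m},x_2,\ldots,x_c)$. Its stable class is thus $m\langle1,-1\rangle\in\mathrm{GW}(k)$ \cite[Lemma 3.14 and Corollary 6.43]{Mor12}. Since composition of stable maps is bilinear,
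\[
\sigma(J',f')=\langle1,-1\rangle\circ(m[\varphi])=0.
\]
By (a) and (b), the ideal $J'$ is generated by $c$ elements.
\end{proof}

\end{document}
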